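\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\Ad}{\mathbb A}
\newcommand{\Af}{\mathbf A}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Mat}{Mat}
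\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Frobenius-twisted loop groups]{Frobenius-twisted loop groups and the local Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

There is more than one way to twist a loop group. Two of them are relevant here.

In the first, the field of Laurent series is kept and the group is changed. This is the theory of Pappas and Rapoport \cite{PR}. A reductive group over $k((t))$, which need not be defined over $k$, gives an ind-group scheme whose connected components are indexed by the Kottwitz homomorphism. A theory of perverse sheaves in this setting is called for in \cite{PR}. For the twisted affine Grassmannians it was supplied by Zhu \cite{Zh} and Richarz \cite{Ri}, in terms of the dual group.

In the second, the group is kept and the field is changed. Let $k$ be an algebraic closure of $\FF_q$, and consider the skew field
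\[
\K=k((\tau^{-1})),\qquad \tau c=c^q\tau\quad (c\in k),
\]
known from the theory of Drinfeld modules \cite{Dr}. We call $\K^\times$ the \emph{Frobenius-twisted loop group} of $GL_1$. Its connected components are indexed by the degree in $\tau$. The component of degree $n\ne0$ is a single conjugacy class, and the centralizer of any of its points is the multiplicative group of a division algebra of degree $|n|$ over a local field. By the local Langlands correspondence, the conjugation equivariant sheaves on this one group therefore record local Galois representations of every dimension, with arbitrary ramification. On the other hand, the additive group $\K$ has a Fourier transform, and this does not preserve the degree.

We prove that the resulting symmetry is Laumon's local Fourier transform. This gives an exact identity between the characters of discrete series representations of general linear groups of \emph{different} ranks.

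To state it we need some notation. Fix a prime $\ell\nmid q$, an isomorphism $\Ql\simeq\mathbf C$, and a non-trivial character $\psi$ of $\FF_q$. Put $\psi_m=\psi\circ{\rm Tr}_{\FF_{q^m}/\FF_q}$. Let $F=\FF_q(z)$. For an integer $n\neq0$, let $o(n)$ be the place $z=\infty$ if $n>0$, and the place $z=0$ if $n<0$. A \emph{parameter of degree $n$} is an indecomposable, Frobenius semi-simple $\ell$-adic representation $\sigma$ of the Weil group of $F_{o(n)}$, of dimension $|n|$. It is \emph{unipotent} if inertia acts unipotently. For example, every ramified irreducible representation is a non-unipotent parameter. If $\sigma$ has Swan conductor $s\ne n$, we apply to it the local Fourier transform of \cite{La1},
\[
\F=\F_\psi^{(0,\infty)}\ \text{ if } n<0,\qquad
\F=\F_\psi^{(\infty,\infty)}\ \text{ if } 0<n<s,\qquad
\F=\F_\psi^{(\infty,0)}\ \text{ if } n>s .
\]
We denote the coordinate of the dual line again by $z$. In all three cases $\F\sigma$ is a parameter of degree $s-n$ and Swan conductor $s$.

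Let $a\in\K$ have degree $n$. Its centralizer $D_a$ is a central division algebra of degree $|n|$ over $F_{o(n)}$, via $z\mapsto a$. The local Langlands and Jacquet--Langlands correspondences attach to $\sigma$ an irreducible representation $\rho_{\sigma,a}$ of $D_a^\times$. For $m\ge1$, let
\[
D_m=\FF_{q^m}((\tau^{-1}))
\]
be the centralizer of $\tau^m$. If $a\in D_m$, then $\tau^m\in D_a$. We may therefore define a function on $D_m$ by
\begin{equation}\label{defPhi}
\Phi_{\sigma,m}(a)=(-1)^{n-1}q^{-mn/2}\,\tr\rho_{\sigma,a}(\tau^{-m})\quad\text{if }\deg a=n,
\end{equation}
and $\Phi_{\sigma,m}(a)=0$ otherwise. It is locally constant with compact support, and as $m$ varies these functions determine the whole character of $\rho_{\sigma,a}$. Let $\res(a)$ be the coefficient of $\tau^0$ in $a$, and let $da$ be the Haar measure on $D_m$ for which $\{\deg a<0\}$ has volume $1$.

\begin{thm}\label{A}
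Let $\sigma$ be a non-unipotent parameter of degree $n$ and Swan conductor $s\ne n$. Then, for all $m\ge1$ and all $b\in D_m$,
\[
\Phi_{\F\sigma,m}(b)=-\int_{D_m}\Phi_{\sigma,m}(a)\,\psi_m(\res(ab))\,da .
\]
\end{thm}

There is no hypothesis on the characteristic or on the wildness of $\sigma$. For $m=1$ the integral is an ordinary Fourier transform on the local field $D_1$. Each $a$ of degree $n$ makes $D_1$ a totally ramified extension of $F_{o(n)}$. When this extension is separable, $q^{n/2}\Phi_{\sigma,1}(a)$ is the value at the uniformizer $\tau^{-1}$ of the Harish-Chandra character of the representation of $GL_{|n|}(F_{o(n)})$ attached to $\sigma$.

The local Fourier transform has long been used on the Galois side of the Langlands correspondence. It enters Laumon's product formula \cite{La1}, Henniart's proof of the numerical correspondence \cite{He}, and the recent local constructions for $GL_3$ and $GL_4$ in \cite{LC}. Fu \cite{Fu} and Abbes and Saito \cite{AS} computed it for monomial representations which satisfy a condition on their ramification. On the automorphic side, additive Fourier transforms were used by Hrushovski and Kazhdan \cite{HK} and by Weinstein \cite{We} to compare central simple algebras of the \emph{same} degree. We know of no earlier relation between the characters attached to $\sigma$ and to $\F\sigma$.

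Theorem \ref{A} has the following geometric form. Let $V_n$ be the perfect affine space of series $a_n\tau^n+\dots+a_{n-s}\tau^{n-s}$, taken modulo lower terms, and let $j:X_n\to V_n$ be the open subset $a_n\ne0$. The spaces $V_n$ and $V_{s-n}$ are dual under $\res(ab)$. If $\sigma$ extends to the Galois group, it defines an irreducible conjugation equivariant lisse sheaf $\LL_\sigma$ on $X_n$, cf.~section \ref{loop}.

\begin{thm}\label{B}
Let $\sigma$ be as in Theorem \ref{A}, and assume that it extends to the Galois group. Then the Fourier--Deligne transform of $j_!\LL_\sigma$ is $j_!\LL_{\F\sigma}(-s/2)$.
\end{thm}

The model for this statement is Lusztig's study of Fourier transforms of equivariant sheaves on a Lie algebra \cite{Lu}. Taking the stalk at $\tau^{s-n}$, we find the representation of a division algebra attached to $\F\sigma$ in the middle cohomology of $X_n$, a perfect affine variety of dimension $s+1$.

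We mention two consequences.

\begin{cor}\label{C}
Let $\sigma$ be a parameter of Swan conductor $s\ge1$ whose dimension is congruent to $\pm1$ modulo $s$. Then $\sigma$ arises from a character $\chi$ by a sequence of local Fourier transforms and substitutions $z\mapsto1/z$. The character of $\rho_{\sigma,a}$ is given, at all non-zero elements of the maximal ideal of $D_a$, by explicit finite sums formed from $\chi$ and $\psi$.
\end{cor}

This includes totally wild representations. For the second consequence, let $\sigma_1$ be a non-unipotent parameter of degree $m>0$, and let $\rho_{\sigma_1}$ be the corresponding representation of $D_m^\times$. Put
\[
S(\sigma,\sigma_1)=q^{mn/2}\int_{D_m^\times}\Phi_{\sigma,m}(a)\,\tr\rho_{\sigma_1}(a)\,d^\times a .
\]
This pairing turns $\F$ into multiplication by a local constant.

\begin{cor}\label{D}
For $\sigma$ as in Theorem \ref{A},
\[
S(\F\sigma,\sigma_1^\vee)=(-q^{1/2})^m\,\varepsilon(\tfrac12,\sigma_1,\psi\circ\res)\,S(\sigma,\sigma_1).
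\]
\end{cor}

The proof has a local and a global part. The local part shows that the Fourier transform of $j_!\LL_\sigma$ comes from \emph{some} parameter $\sigma^\sharp$. To identify $\sigma^\sharp$ we apply Poisson summation to the lattice $\FF_{q^m}[\tau]$ in $D_m$. Both sides of the Poisson formula are sums over plane curves with coordinates $z=a$ and $t=\tau^m$. When the roles of $z$ and $t$ are exchanged, they become the geometric sides of trace formulas for two general linear groups over $F$. The exchange goes back to Drinfeld's description of elliptic modules over finite fields \cite{Dr}, comp.~\cite{La2}. Lafforgue's theorem \cite{Laf} and Laumon's principle of stationary phase then give $\sigma^\sharp=\F\sigma$. In particular, we use the Langlands correspondence and do not reprove it.

In section \ref{loop} we describe the equivariant sheaves on the loop group, and in section \ref{fourier} we construct $\sigma^\sharp$. Section \ref{poisson} contains the Poisson formula, and section \ref{curves} rewrites it in terms of plane curves. The test functions for the trace formula are constructed in section \ref{test}. The theorems are proved in section \ref{proof}, and the corollaries in section \ref{conseq}.

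\section{The Frobenius-twisted loop group}\label{loop}

\subsection{}
We regard $\K$ as the functor $R\mapsto R((\tau^{-1}))$ on perfect $\FF_q$-algebras, so that $\K(\FF_{q^m})=D_m$. Passing to perfections does not change \'etale sites. Let $\K_{\le n}$ consist of the series $\sum_{i\le n}a_i\tau^i$, and let $\K_n$ be the locus where $a_n$ is invertible. Put $U^0=\K_0$ and $U^i=1+\K_{\le-i}$ for $i\geq1$. We use the same symbols for the corresponding subgroups of $D_h^\times$. For fixed $s\ge0$ put
\[
V_n=\K_{\le n}/\K_{\le n-s-1},\qquad X_n=\K_n/\K_{\le n-s-1},\qquad \bar G=U^0/U^{s+1}.
\]
The connected perfect algebraic group $\bar G$ acts on $V_n$ and $X_n$ by conjugation. Conjugation by $\tau$ raises the coefficients to the $q$-th power. We call a finite-dimensional smooth representation of $D_h^\times$ \emph{integral} if the eigenvalues of $\tau$ are $\ell$-adic units.

\begin{prop}\label{lang}
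Let $n\ne0$ and $h=|n|$.

a) Every element of $\K_n(k)$ has the form $g\tau^ng^{-1}$ with $g\in U^0(k)$.

b) There is an equivalence $\rho\mapsto\LL_\rho$ from the integral representations of $D_h^\times/U^{s+1}$ to the $\bar G$-equivariant lisse $\Ql$-sheaves on $X_n$.

c) If $a=g\tau^ng^{-1}$ lies in $D_m$, then the trace of the geometric Frobenius of $\FF_{q^m}$ on the stalk of $\LL_\rho$ at $a$ is $\tr\rho(g^{-1}\tau^{-m}g)$.
\end{prop}

\begin{proof}
We have $g\tau^ng^{-1}=g\,(\tau^ng\tau^{-n})^{-1}\tau^n$. By Lang's theorem the orbit map $\bar G\to X_n$ of $\tau^n$ is thus, over $k$, a connected Galois covering with group $H=\bar G(\FF_{q^h})$. Its fibers are finite, so (a) follows by passing to the limit over $s$.

The equivariant sheaves are those which become constant on $\bar G_k$. They correspond to the continuous representations of $H\rtimes\Gal(k/\FF_q)$, which is the profinite completion of $D_h^\times/U^{s+1}=H\rtimes\tau^{\Z}$. This is (b). Explicitly, $\LL_\rho=\bar G\times^H\rho$, and the arithmetic Frobenius acts by $(g,v)\mapsto(\tau g\tau^{-1},\rho(\tau)v)$. On the stalk at $a$, its $m$-th power sends $(g,v)$ to $(g,\rho(g^{-1}\tau^mg)v)$. Taking the inverse gives (c).
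\end{proof}

The passage from $a$ to $g^{-1}\tau^{-m}g$ is a form of Shintani descent \cite{Sh}.

\subsection{}
Identify $F_{o(n)}$ with the center of $D_h$ by $z\mapsto\tau^n$. We normalize class field theory so that uniformizers correspond to geometric Frobenius elements. By \cite{LRS} and \cite{Ba2} there are bijections $\sigma\mapsto\pi_\sigma\mapsto\rho_\sigma$ between the parameters of degree $n$, the essentially square integrable representations of $GL_h(F_{o(n)})$, and the irreducible smooth representations of $D_h^\times$. They respect twists, isomorphisms of local fields, and local constants. The character $\Theta_\sigma$ of $\pi_\sigma$ satisfies
\begin{equation}\label{JL}
\Theta_\sigma(\gamma)=(-1)^{h-1}\tr\rho_\sigma(\delta)
\end{equation}
if $\gamma$ and $\delta$ have the same separable irreducible characteristic polynomial.

We say that $\rho_\sigma$ has \emph{level} $s$ if it is trivial on $U^{s+1}$ but not on $U^s$. Its conductor is then $h+s$, cf.~\cite{BF}. Hence $\rho_\sigma$ has level $s$ if and only if $\sigma$ is non-unipotent with Swan conductor $s$. Also, $\rho_\sigma$ is integral if and only if $\sigma$ extends to the Galois group. In this case we call $\sigma$ integral and put $\LL_\sigma=\LL_{\rho_\sigma}$.

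For $a=g\tau^ng^{-1}$ we have $\rho_{\sigma,a}(x)=\rho_\sigma(g^{-1}xg)$. So $\Phi_{\sigma,m}$ is $(-1)^{n-1}q^{-mn/2}$ times the trace function of $j_!\LL_\sigma$. Twisting $\sigma$ by the unramified character with Frobenius eigenvalue $\lambda$ multiplies $\Phi_{\sigma,m}$ by $\lambda^m$, and every parameter is such a twist of an integral one.

\begin{Remark}\label{determine}
Every $\delta\in D_h$ of degree $-m<0$ has the form $g^{-1}\tau^{-m}g$, by Proposition \ref{lang} (a). Then $g\tau^ng^{-1}$ commutes with $\tau^m$, so it lies in $D_m$. Hence the functions $\Phi_{\sigma,m}$ give the character of $\rho_\sigma$ at all elements of negative degree. These values determine the central character, and then $\rho_\sigma$ and $\sigma$.
\end{Remark}

\section{The Fourier transform of equivariant sheaves}\label{fourier}

\subsection{}
For $\Phi\in C_c^\infty(D_m)$ put $\hat\Phi(b)=\int\Phi(a)\psi_m(\res(ab))\,da$. The annihilator of $\K_{\le i}$ is $\K_{\le-i-1}$. It follows that the Fourier transform of $\hat\Phi$ is $q^m\Phi(-a)$.

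\begin{prop}\label{sharp}
Let $\sigma$ be a non-unipotent parameter of degree $n$ and Swan conductor $s$, and assume that $n'=s-n\ne0$. There is a unique non-unipotent parameter $\sigma^\sharp$ of degree $n'$ and Swan conductor $s$ such that
\[
\Phi_{\sigma^\sharp,m}=-\hat\Phi_{\sigma,m}\qquad\text{for all } m\ge1 .
\]
If $\sigma$ is integral, so is $\sigma^\sharp$, and $\FT(j_!\LL_\sigma)\simeq j_!\LL_{\sigma^\sharp}(-s/2)$.
\end{prop}

\begin{proof}
Uniqueness is Remark \ref{determine}. For existence we may assume that $\sigma$ is integral. Write $a=\sum a_i\tau^i$ on $V_n$ and $b=\sum\tau^ib_i$ on $V_{n'}$. Then $\res(ab)=\sum a_ib_{-i}$ is the standard pairing between two affine spaces of dimension $s+1$. Let $\FT$ be the Fourier--Deligne transform with kernel $\LL_\psi(\res(ab))[s+1]$, in either direction. It preserves perversity, and its square is $[-1]^*(-s-1)$, cf.~\cite{La1}, 1.2 and 1.3.

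The expressions $\res(xy)$ and $\res(yx)$ differ, term by term, by powers of Frobenius. Their difference is therefore of the form $\varphi^q-\varphi$ for a regular function $\varphi$. This shows that the kernel is symmetric in $a$ and $b$. Applied to $x=g$ and $y=abg^{-1}$, it also shows that the kernel is equivariant for the diagonal action of $\bar G$. By base change, $\FT$ preserves equivariance.

Let $\LL=\LL_\rho$ be any equivariant lisse sheaf on $X_n$. We claim that
\begin{equation}\label{clean}
\FT(j_!\LL)\text{ vanishes outside }X_{n'}\iff\rho^{U^s}=0 .
\end{equation}
Indeed, the restriction of $\FT(j_!\LL)$ to the hyperplane $b_{n'}=0$ is, up to a shift, the Fourier transform of ${\rm pr}_!j_!\LL$, where ${\rm pr}$ forgets the coordinate $a_{n-s}$. The group $\bar G$ permutes the fibers of ${\rm pr}|X_n$ transitively. The fiber through $\tau^n$ is $(U^s/U^{s+1})\tau^n$, a copy of $\mathbf G_a$ if $s>0$ and of $\mathbf G_m$ if $s=0$. On it, $\LL$ is the sum of the Lang local systems attached to the characters occurring in $\rho|U^s$. The cohomology with compact supports of such a local system vanishes exactly when the character is non-trivial. This proves (\ref{clean}).

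Let $\mathcal C_n$ be the category of those $\LL_\rho$ with $\rho^{U^s}=0$. Its simple objects correspond to the integral irreducible representations of level $s$. Let $\LL\in\mathcal C_n$. Since $j$ is affine, $\FT(j_!\LL)[s+1]$ is perverse. It is equivariant, and it vanishes outside the orbit $X_{n'}$. Hence $\FT(j_!\LL)=j_!\LL'$ for an equivariant lisse sheaf $\LL'$. By Fourier inversion and (\ref{clean}) for $n'$, we have $\LL'\in\mathcal C_{n'}$. Thus $\FT$ induces an equivalence $\mathcal C_n\simeq\mathcal C_{n'}$, and it takes simple objects to simple objects.

We may therefore define $\sigma^\sharp$ by $\FT(j_!\LL_\sigma)=j_!\LL_{\sigma^\sharp}(-s/2)$. The trace formula gives, for $b\in D_m$ of degree $n'$,
\begin{equation}\label{finite}
\tr\rho_{\sigma^\sharp,b}(\tau^{-m})=(-1)^{s+1}q^{-ms/2}\sum_{a\in X_n(\FF_{q^m})}\tr\rho_{\sigma,a}(\tau^{-m})\,\psi_m(\res(ab)),
\end{equation}
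and the sum vanishes if $\deg b<n'$. The function $\Phi_{\sigma,m}$ is invariant under translation by $\K_{\le n-s-1}(\FF_{q^m})$, a group of volume $q^{m(n-s)}$. So $\hat\Phi_{\sigma,m}(b)=0$ if $\deg b>n'$, and (\ref{finite}) is the asserted identity.
\end{proof}

\subsection{}\label{reduction}
Theorems \ref{A} and \ref{B} now amount to the equality $\sigma^\sharp=\F\sigma$.

By \cite{La1}, 2.4.3, the functor $\F^{(0,\infty)}$ is an equivalence from all representations at $0$ to those of slopes $<1$ at $\infty$, and $\F^{(\infty,0)}\F^{(0,\infty)}=[-1]^*(-1)$. The functor $\F^{(\infty,\infty)}$ is an auto-equivalence of the representations of slopes $>1$. These functors commute with unramified twists and change rank and Swan conductor as stated in the introduction. The parameters are the indecomposable representations with pairwise non-isomorphic irreducible constituents, so $\F$ takes parameters to parameters. A parameter is determined by its constituents.

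It suffices to treat the case $n>0$. Indeed, suppose that this case is known, and let $n<0$. Applying it to $\F\sigma$ we get
\[
-\hat\Phi_{\F\sigma,m}(a)=\Phi_{[-1]^*\sigma(-1),m}(a)=q^m\Phi_{\sigma,m}(-a),
\]
and Fourier inversion gives $\Phi_{\F\sigma,m}=-\hat\Phi_{\sigma,m}$.

\emph{Until the end of section \ref{proof}, $\sigma$ is an integral non-unipotent parameter of degree $h>0$ and Swan conductor $s\neq h$. We put $n'=s-h$, $h'=|n'|$ and $o'=o(n')$.}

\section{Poisson summation}\label{poisson}

\subsection{}\label{aux}
We need some auxiliary data. Let $d\ge3$, $\nu=dh$, $Q=q^\nu$ and $\kappa=\FF_Q$. By a generator of a finite field we mean an element which generates it as a field over $\FF_q$. Let $x_1,x_2$ be non-conjugate generators of $\FF_{q^d}$, with minimal polynomials $\rr_1,\rr_2\in\FF_q[z]$. We identify $\FF_q[z]/\rr_i$ with $\FF_{q^d}$ by $z\mapsto x_i$. Finally, let $c$ be a function on $\kappa^\times$ which is supported on the generators of $\kappa$. We shall choose $d$ and $c$ in Lemma \ref{choice}. Put
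\[
\eta(g)=\sum_{t_0\in\kappa\text{ eigenvalue of }g}c(t_0),\qquad
\beta(y)=\psi_\nu(-x_1y)-\psi_\nu(-x_2y),
\]
for $g\in GL_h(\FF_{q^d})$ and $y\in\kappa$. Note that $\beta(0)=0$. This is the reason for using two elements $x_i$: it will remove all non-elliptic terms from the trace formula.

\subsection{}
Fix $m\ge1$, and put
\[
t=\tau^m,\qquad \Lambda=\FF_{q^m}[\tau],\qquad \D=\Lambda\otimes_{\FF_q[t]}\FF_q(t).
\]
Then $\D$ is a central division algebra of degree $m$ over $\FF_q(t)$. Its completions at $t=\infty$ and $t=0$ are the division algebras $D_m$ and $\FF_{q^m}((\tau))$. At every other place $v$ we have $\Lambda_v\simeq\Mat_m(\OO_v)$. If $a\in\D$ is integral at $t=0$, we write $a(0)\in\FF_{q^m}$ for its class modulo $\tau$.

The ring $\Lambda$ acts on $k$ by additive polynomials. Let $a\in\Lambda$ have degree $h$. The kernel of $\rr_i(a)$ is an $\FF_{q^d}$-vector space of dimension at most $h$, with equality if and only if $\rr_i(a(0))\ne0$. In the case of equality put $W_i(a)=\eta(t\,|\ker\rr_i(a))$, and otherwise put $W_i(a)=0$. For $\theta\in\FF_{q^m}$ define
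\begin{equation}\label{defH}
H_m(\theta)=\sum_{a\in\Lambda,\ a(0)=\theta}\Phi_{\sigma,m}(a)\,\bigl(W_1(a)-W_2(a)\bigr).
\end{equation}

Next let $t_0$ be a generator of $\kappa$, with minimal polynomial $\qq\in\FF_q[t]$. Identify the completion of $\FF_q[t]$ at $\qq$ with $\kappa[[t-t_0]]$, and $\Lambda/\qq\Lambda$ with $\Mat_m(\kappa)$. For $b\in\qq^{-1}\Lambda$, let $Y(b)\in\Mat_m(\kappa)$ be the class of $(t/t_0-1)b$. Define
\begin{equation}\label{defH'}
H'_m(\theta)=Q^{-m}\sum_{t_0}c(t_0)\sum_{\substack{b\in\qq^{-1}\Lambda,\ b(0)=\theta\\ {\rm rk}\,Y(b)=1}}\Phi_{\sigma^\sharp,m}(b)\,\beta(\tr Y(b)).
\end{equation}
All these sums are finite. Let $\mathsf K$ be the Grothendieck group of constructible $\Ql$-sheaves on $\Af^1_{\FF_q}$, tensored with $\Ql$.

\begin{prop}\label{pois}
There is $\mathcal H\in\mathsf K$ such that, for every $m$, the trace function of $\mathcal H$ on $\FF_{q^m}$ is $H_m$, and that of $\FT(\mathcal H)$ is $H'_m$.
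\end{prop}

\begin{proof}
Consider the perfect scheme of polynomials $a_0+\dots+a_h\tau^h$ with $a_h\ne0$. It maps to $X_h$. On its open subset $\rr_i(a_0)\ne0$, the kernel of $\rr_i(a)$ defines a $GL_h(\FF_{q^d})$-torsor. Since $\eta$ is a linear combination of characters, the summand in (\ref{defH}) is a linear combination of trace functions of sheaves, independent of $m$. Let $\mathcal H$ be its direct image with compact supports under $a\mapsto a_0$. It remains to show that
\begin{equation}\label{FTH}
H'_m(\xi)=-\sum_{\theta\in\FF_{q^m}} H_m(\theta)\,\psi_m(\theta\xi).
\end{equation}

Fix $t_0$. For $a\in\Lambda$, with class $\bar a\in\Mat_m(\kappa)$, let $N_{t_0,i}(a)$ be the number of lines in $\kappa^m$ on which $\bar a$ acts by $x_i$. The simple $\Lambda/\qq\Lambda$-module $\kappa^m$ is realized as $\ker\qq(t)\subset k$. A line as above is thus an $\FF_q[a,t]$-submodule of $k$ isomorphic to $\kappa$, with $(a,t)$ acting by $(x_i,t_0)$. It has $Q$ elements and lies in $\ker\rr_i(a)$. If $\deg a=h$, it must be all of $\ker\rr_i(a)$. Hence, for such $a$,
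\begin{equation}\label{WN}
N_{t_0,i}(a)\in\{0,1\},\qquad W_i(a)=\sum_{t_0}c(t_0)N_{t_0,i}(a).
\end{equation}

The condition $\bar av=x_iv$ is detected by the average of $\psi_\nu(v^*(\bar av)-x_iv^*(v))$ over all linear forms $v^*$. Let $v$ run through representatives of the lines, and let $v^*\ne0$. Then $v\otimes v^*$ runs once through the matrices of rank one. The terms with $v^*=0$ do not depend on $i$. Therefore
\begin{equation}\label{rankone}
N_{t_0,1}(a)-N_{t_0,2}(a)=Q^{-m}\sum_{{\rm rk}\,Y=1}\beta(\tr Y)\,\psi_\nu(\tr(\bar aY)).
\end{equation}

For $x\in\D$, the trace of $\res(x)$ to $\FF_q$ is the constant term of the expansion of the reduced trace ${\rm Trd}(x)$ at $t=\infty$. The residue theorem for ${\rm Trd}(ab)\,dt/t$ thus gives
\[
\psi_m(\res(ab))=\psi_m(a(0)b(0))\,\psi_\nu(\tr(\bar aY(b))),\qquad a\in\Lambda,\ b\in\qq^{-1}\Lambda .
\]
The lattice $\Lambda\subset D_m$ has covolume $1$ and annihilator $\tau\Lambda$. The map $b\mapsto(b(0),Y(b))$ is a bijection from $\qq^{-1}\Lambda/\tau\Lambda$ to $\FF_{q^m}\times\Mat_m(\kappa)$. So the Poisson formula reads
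\[
\sum_{a\in\Lambda}\Phi_{\sigma,m}(a)\,\psi_m(a(0)\xi)\,\psi_\nu(\tr(\bar aY))
=\sum_{\substack{b\in\qq^{-1}\Lambda\\ b(0)=\xi,\ Y(b)=Y}}\hat\Phi_{\sigma,m}(b).
\]
Together with (\ref{WN}), (\ref{rankone}) and Proposition \ref{sharp}, this gives (\ref{FTH}).
\end{proof}

\section{Spectral curves}\label{curves}

In this section $\theta$ is a generator of $\FF_{q^m}$, with minimal polynomial $\pp\in\FF_q[z]$. On general linear groups over local fields, and on the multiplicative groups of local fields and local division algebras, we use the Haar measure which gives volume $1$ to a maximal compact subgroup. Orbital integrals $O_\gamma$ are formed with these measures.

\subsection{}
The following notion describes both conjugacy classes in $\D$ and conjugacy classes in $GL_r(F)$.

\begin{Definition}
A \emph{spectral curve} is a pair $C=(E,t)$, taken up to isomorphism over $F$, where $E=F(t)$ is a finite extension of $F$ and $t$ has exactly one pole $\infty_C$ and exactly one zero $0_C$. We require this zero to be simple and to lie over $\pp$, with trivial residue field extension.
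\end{Definition}

Let $R=\FF_q[z,t]\subset E$. For a closed point $P$ of ${\rm Spec}\,R$, let $E_P$ be the product of the completions of $E$ at the places centered at $P$. Put
\[
I_P=\sum_L\vol({\rm Aut}\,L)^{-1},
\]
where $L$ runs through the $E_P^\times$-orbits of $\hat R_P$-lattices in $E_P$. Then $I_P=1$ if $P$ is a regular point. Let $\varpi_C$ be a uniformizer at $\infty_C$, and put
\[
\vol(C)=\vol(E^\times\backslash\Ad_E^\times/\varpi_C^{\Z}),\qquad \mass(C)=\vol(C)\prod_PI_P .
\]

The numbers $I_P$ are symmetric in $z$ and $t$, and we use this as follows. Let $(u,u')$ be $(z,t)$ or $(t,z)$, and let $v$ be a finite place of $\FF_q(u)$. Let $E'$ be the product of the completions of $E$ at those places over $v$ where $u'$ is regular, and let $l$ be its dimension over $\FF_q(u)_v$. Then
\begin{equation}\label{lattice}
O_{u'}(1_{\Mat_l(\OO_v)})=\prod_{P\mid v}I_P .
\end{equation}
Indeed, the left side is the weighted count of lattices in $E'$ which are stable under the subring $\OO_v[u']=\prod_{P\mid v}\hat R_P$.

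\begin{lemma}\label{classes}
a) Sending $a$ to the field $E=\FF_q(t)(a)$, with $z=a$, gives a bijection from the conjugacy classes in $\D$ which contain an element with $a(0)=\theta$ and $\deg a\neq0$ to the spectral curves $C$ for which $\infty_C$ lies over $0$ or $\infty$.

b) If $\deg a=n$, then $\infty_C$ lies over $o(n)$, with local degree $|n|$.

c) For each place $v\ne0,\infty$ of $\FF_q(t)$, let $\varphi_v\in C_c^\infty(\D_v)$ be invariant under conjugation by $\Lambda_v^\times$, and equal to $1_{\Lambda_v}$ for almost all $v$. Then
\[
\sum_{a'\sim a,\ a'(0)=\theta}\ \prod_v\varphi_v(a')=(q^m-1)\vol(C)\prod_vO_a(\varphi_v).
\]
\end{lemma}

\begin{proof}
A subfield of $\D$ containing $t$ has only one place over each of $t=0$ and $t=\infty$. If $a(0)=\theta$, the place of $E$ over $t=0$ has degree $m$. So it is unramified over $\FF_q(t)$, and $E$ is a separable maximal subfield. The functions $\deg$ and $-\deg(\infty_C)\,v_{\infty_C}$ on $E^\times$ are proportional, and both take the value $m$ at $t$. Hence they are equal, which gives (b) and shows that $(E,t)$ is a spectral curve.

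Conversely, a spectral curve has degree $m$ over $\FF_q(t)$ and remains a field at both ramified places of $\D$. So it embeds in $\D$, uniquely up to conjugacy. After conjugation by a power of $\tau$, the image of $z$ reduces to $\theta$. This proves (a).

For (c), let $\varphi_0$ be the characteristic function of $\theta+\tau\FF_{q^m}[[\tau]]$. The elements which conjugate $a$ into this set form a single double coset $E_{0_C}^\times\FF_{q^m}[[\tau]]^\times$. Hence $O_a(\varphi_0)=1$. Every right ideal of $\Lambda$ is principal, and $\Lambda^\times=\FF_{q^m}^\times$. Therefore the group of ideles of $\D$ away from $t=\infty$ has covolume $(q^m-1)^{-1}$ modulo $\D^\times$, and the sum in (c) is unchanged if $\varphi_0\prod\varphi_v$ is conjugated by such an idele. Integrating over this quotient and unfolding gives the formula.
\end{proof}

\subsection{}
We introduce two finite sets of spectral curves.

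Let $\mathcal S$ consist of those $C$ with $[E:F]=h$ for which $\infty_C$ is the only pole of $z$. If $\Delta(z,t)$ is the equation of $C$, put
\[
W_i(C)=\sum_{\Delta(x_i,t_0)=0}c(t_0),\qquad W(C)=W_1(C)-W_2(C).
\]

Let $\mathcal S'$ consist of those $C$ which satisfy the following conditions.
\begin{itemize}
\item The place $\infty_C$ lies over $o'$, with local degree $h'$.
\item Apart from $\infty_C$, the function $z$ has exactly one pole $w$, and there is an $F_\infty$-isomorphism $E_w\simeq\kappa((z^{-1}))$.
\item Under such an isomorphism, $t=t_0(1+yz^{-1}+\cdots)$, where $t_0$ is a generator of $\kappa$ and $y\ne0$.
\end{itemize}
Put $W'(C)=\sum c(t_0)\beta(y)$, the sum being over the $\nu$ isomorphisms. The curves in $\mathcal S'$ have degree
\begin{equation}\label{defr}
r'=\nu+\max(n',0)
\end{equation}
over $F$.

The extension $E/F$ is separable if $C\in\mathcal S'$, because $w$ is unramified. It is also separable if $C\in\mathcal S$ and $W_i(C)\ne0$, because $\Delta(x_i,t)$ is then irreducible of degree $h$. In the next statement, characters are evaluated at the element $t^{-1}$ of the completion $E_{\infty_C}$.

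\begin{prop}\label{count}
We have
\begin{align*}
H_m(\theta)&=(q^m-1)\,q^{-mh/2}\sum_{C\in\mathcal S}\mass(C)\,W(C)\,\Theta_\sigma(t^{-1}),\\
H'_m(\theta)&=(q^m-1)\,q^{-m(\nu+n'/2)}\sum_{C\in\mathcal S'}\mass(C)\,W'(C)\,\Theta_{\sigma^\sharp}(t^{-1}).
\end{align*}
\end{prop}

\begin{proof}
The conjugacy classes which occur in (\ref{defH}) correspond to curves in $\mathcal S$. Up to a constant factor, $\Delta$ is the reduced characteristic polynomial of $a$. By (\ref{WN}) we have $N_{t_0,i}(a)=1$ if $\Delta(x_i,t_0)=0$, and $N_{t_0,i}(a)=0$ otherwise. So $W_i(a)=W_i(C)$. The first formula now follows from Lemma \ref{classes}, (\ref{lattice}) and (\ref{JL}).

For the second formula fix $\qq$. Define $\varphi_\qq$ on $\qq^{-1}\Lambda_\qq$ by $\varphi_\qq(b)=\sum_{\qq(t_0)=0}c(t_0)\beta(\tr Y(b))$ if $Y(b)$ has rank one, and extend it by zero. Suppose that $\varphi_\qq(b)\ne0$. Then $y=\tr Y(b)\ne0$, so $Y(b)$ is semi-simple of rank one. By Hensel's lemma the standard lattice decomposes as $L_1\oplus L_2$, where $b$ preserves $L_2$, and $L_1$ is spanned by an eigenvector with eigenvalue $y/(t/t_0-1)+\cdots$. It follows that every conjugacy class which contributes to (\ref{defH'}) corresponds to a curve in $\mathcal S'$ with $w\mid\qq$.

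Conversely, let $C$ be such a curve. Since $y\ne0$, the field $E_w$ has degree one over $\FF_q(t)_\qq$. Write $E\otimes\FF_q(t)_\qq=E_w\times E'$. The lattices which contribute to $O_z(\varphi_\qq)$ are the sums of an arbitrary lattice in $E_w$ and a $z$-stable lattice in $E'$. Each has weight $W'(C)$. By (\ref{lattice}), $O_z(\varphi_\qq)=W'(C)\prod_{P\mid\qq}I_P$, and we conclude as before.
\end{proof}

\section{Test functions}\label{test}

\subsection{}
Let $o\in\{0,\infty\}$, and let $\OO$, $\varpi$ and $v$ be the ring of integers, a uniformizer and the valuation of $F_o$. We write $\mu\otimes\lambda$ for the twist of a representation $\mu$ by $\lambda^{v\circ\det}$.

Let $\pi$ be an essentially square integrable representation of $GL_l(F_o)$, with central character $\omega$ and character $\Theta$. Let $f$ be a pseudo-coefficient of $\pi$, cf.~\cite{Ba1}. It has compact support modulo the center and transforms by $\omega^{-1}$. Among the representations with central character $\omega$, it has trace $1$ on $\pi$, and trace $0$ on the other essentially square integrable ones and on all properly induced ones. Consequently, an irreducible representation on which $f$ has non-zero trace has the same cuspidal support as $\pi$. The orbital integrals of $f$ vanish at non-elliptic regular elements. At an elliptic regular element,
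\[
\int_{F_o^\times\backslash GL_l(F_o)}f(g^{-1}\gamma g)\,dg=\Theta(\gamma^{-1}).
\]
After applying an idempotent of the Bernstein center, we may assume that $f$ lies in the Bernstein component of $\pi$.

Let $f_m$ be equal to $l\cdot f$ on $\{v(\det g)=-m\}$, and zero elsewhere. This function has compact support and lies in the same Bernstein component. If $\gamma$ is elliptic regular with $v(\det\gamma)=-m$, then
\begin{equation}\label{orb}
O_\gamma(f_m)=(\text{residue degree of }F_o(\gamma)/F_o)\cdot\Theta(\gamma^{-1}).
\end{equation}
For irreducible $\mu$, Fourier inversion on $\Z/l\Z$ gives
\begin{equation}\label{trfm}
\tr\mu(f_m)=\sum_\lambda\lambda^m\,\tr(\mu\otimes\lambda)(f),
\end{equation}
where the sum is over those $\lambda$ for which $\mu\otimes\lambda$ has central character $\omega$.

Now let $r\ge l$, $G=GL_r(F_o)$ and $M=GL_l(F_o)\times GL_{r-l}(F_o)$. Let $N$ and $\bar N$ be the lower and upper block triangular unipotent subgroups. Let $f^\circ$ be a locally constant class function on $GL_{r-l}(\OO)$, extended by zero. For an irreducible representation $\mu$ of $G$ put
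\[
e(\mu)=\sum_{\mu_1\otimes\mu_2}\tr\mu_1(f)\cdot\tr\mu_2(f^\circ).
\]
The sum is over those constituents of the normalized Jacquet module $\mu_N$ for which $\mu_1$ has central character $\omega$. Let $M^+$ consist of the pairs $(g_1,g_2)$ such that the eigenvalues of $g_1$ have absolute value $>1$ and those of $g_2$ have absolute value $1$. The next lemma is a variant of Casselman's theorem \cite{Ca}.

\begin{lemma}\label{ascent}
For all sufficiently large $m$ there is $\tilde f_m\in C_c^\infty(G)$ with the following properties.

a) Every element of the support of $\tilde f_m$ is conjugate to an element of the support of $f_m\otimes f^\circ$, and the latter is contained in $M^+$.

b) For regular $\gamma=(\gamma_1,\gamma_2)\in M^+$, we have $O_\gamma(\tilde f_m)=O_{\gamma_1}(f_m)\,O_{\gamma_2}(f^\circ)$.

c) For irreducible $\mu$, we have $\tr\mu(\tilde f_m)=q^{m(r-l)/2}\sum_\lambda\lambda^m e(\mu\otimes\lambda)$.

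d) If $\mu$ is irreducible and $\mu(\tilde f_m)\ne0$, then $\mu_N$ has a constituent $\mu_1\otimes\mu_2$ with $\mu_1$ in the Bernstein component of $\pi$ and $\mu_2(f^\circ)\ne0$.
\end{lemma}

\begin{proof}
If $r=l$ we take $\tilde f_m=f_m$. In general, $f_{m+l}$ is a multiple of a central translate of $f_m$. Hence there is a principal congruence subgroup $K=1+\varpi^i\Mat_r(\OO)=K_NK_MK_{\bar N}$ such that all $f_m\otimes f^\circ$ are bi-invariant under $K_M$. For the same reason, if $m$ is large, every $g=(g_1,g_2)$ in the support satisfies $g_1^{-1}\equiv0\bmod\varpi$. Then $g\in M^+$, and $KgK=K_N\cdot K_MgK_M\cdot K_{\bar N}$. Define
\[
\tilde f_m(ug\bar u)=\frac{\vol K_M}{\vol K}\,(f_m\otimes f^\circ)(g),\qquad u\in K_N,\ g\in M,\ \bar u\in K_{\bar N},
\]
and extend by zero. This function is bi-invariant under $K$.

Consider the graphs of the linear maps $X:F_o^l\to F_o^{r-l}$ with $X\equiv0\bmod\varpi^i$. The group $K$ acts on them by isometries, and $g$ acts by the strict contraction $X\mapsto g_2Xg_1^{-1}$. So any $\gamma\in KgK$ fixes one of them. In the same way, $\gamma^{-1}$ fixes the graph of a map $F_o^{r-l}\to F_o^l$ divisible by $\varpi^i$. Hence $\gamma$ is conjugate under $K$ to an element of $M\cap KgK=K_MgK_M$. This proves (a).

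An element of $G$ which conjugates one element of $M^+$ into another lies in $M$. So, for $\gamma\in M^+$, the function $x\mapsto\tilde f_m(x^{-1}\gamma x)$ is supported on $MK$. This gives (b).

Since $[K_N:gK_Ng^{-1}]=q^{m(r-l)}$, the surjection $\mu^K\to(\mu_N)^{K_M}$ intertwines $\tilde f_m$ with $q^{m(r-l)/2}f_m\otimes f^\circ$. Its kernel is the generalized null space of $1_{K\zeta K}$, where $\zeta=(\varpi^{-1},1)$, cf.~\cite{Ca}. Now $\tilde f_{m+l}$ is a multiple of $1_{K\zeta K}*\tilde f_m$, and $\dim\mu^K$ is bounded independently of $\mu$, by \cite{Be}. Thus $\tilde f_m$ annihilates the kernel as soon as $m$ exceeds a bound independent of $\mu$. With (\ref{trfm}) this gives (c).

If $\mu_N$ has no constituent as in (d), then every $f_m\otimes f^\circ$ acts on it by zero. The image of $\mu(\tilde f_m)$ then lies in the kernel. The same recursion shows that $\mu(\tilde f_m)=0$ for $m$ beyond a uniform bound.
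\end{proof}

\subsection{}
We now choose the auxiliary data of \S\ref{aux}. Call a character $\chi$ of $\kappa^\times$ \emph{regular} if it is non-trivial and its conjugates under $\Gal(\kappa/\FF_{q^d})$ are distinct. Let $R_\chi$ be the corresponding cuspidal representation of $GL_h(\FF_{q^d})$. Let $\Sigma$ be the set of regular $\chi$ for which there is a cuspidal automorphic representation $\Pi$ of $GL_h(\Ad_F)$ such that
\begin{equation}\label{global}
\Pi_\infty\simeq\pi_\sigma,\qquad \Pi_{\rr_1}\text{ contains }R_\chi^\vee,\qquad \Pi\text{ is unramified elsewhere}.
\end{equation}

\begin{lemma}\label{choice}
If $d$ is large, there is a non-zero function $c=\sum_{\chi\in\Sigma}c_\chi\chi$ which is invariant under $\Gal(\kappa/\FF_{q^d})$ and supported on the generators of $\kappa$.
\end{lemma}

\begin{proof}
Let $B$ be the central division algebra of degree $h$ over $F$ which is split outside $\{\infty,\rr_1\}$ and has $B_\infty\simeq D_h$. Choose a maximal order of $B$ over the projective line, and let $\mathcal U$ be the product of its local unit groups. The global sections of this order form a finite field, of degree dividing $h$ over $\FF_q$. Its multiplicative group $\Gamma=B^\times\cap\mathcal U$ embeds in the residue field $\kappa$ of $B_{\rr_1}$.

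Suppose that $\chi$ is regular and that $\chi|\Gamma$ occurs in $\rho_\sigma|\Gamma$. Then the representation $\rho_\sigma\otimes\chi^{-1}$ of $\mathcal U$ has a constituent in common with $C^\infty(\Gamma\backslash\mathcal U)$. For an idele $\alpha$ of $F$ of degree one, $\Gamma\backslash\mathcal U$ is open in the compact space $B^\times\backslash B^\times(\Ad_F)/\alpha^{\Z}$. So there is an automorphic representation of $B^\times$ which is unramified outside $\{\infty,\rr_1\}$, contains $\chi^{-1}$ at $\rr_1$, and shares a $U^0$-type with $\rho_\sigma$ at $\infty$. Since $D_h^\times/U^0\simeq\Z$, we may twist it so that its component at $\infty$ is $\rho_\sigma$.

Its component at $\rr_1$ corresponds to a supercuspidal representation containing $R_\chi^\vee$, cf.~\cite{BH2}. Its global Jacquet--Langlands transfer \cite{BR} is therefore cuspidal, and satisfies (\ref{global}). Hence $\chi\in\Sigma$.

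At most $2\sqrt Q$ characters are not regular, so $|\Sigma|\ge(Q-1)/(q^h-1)-2\sqrt Q$. The invariant linear combinations of elements of $\Sigma$ form a space of dimension $|\Sigma|/h$. Vanishing on the non-generators imposes at most $2\sqrt Q$ linear conditions. For large $d$ there is a non-zero solution.
\end{proof}

We fix such $d$ and $c$. The character formula of Deligne and Lusztig \cite{DL}, 4.2, shows that $\eta$ is the Deligne--Lusztig induction of $c$. That is,
\begin{equation}\label{eta}
\eta=(-1)^{h-1}\sum_{\chi\in\Sigma}c_\chi\tr R_\chi .
\end{equation}

\subsection{}
Define a class function $\eta'$ on $GL_\nu(\OO_\infty)$ by $\eta'(g)=\sum c(t_0)\beta(y)$, where the sum is over the eigenvalues $t_0(1+yz^{-1}+\cdots)\in\kappa[[z^{-1}]]$ of $g$ for which $t_0$ is a generator. If $\eta'(g)\ne0$, the characteristic polynomial of $g$ has irreducible reduction, and its coefficients are not all in $\FF_q$. Such a $g$ stabilizes only one lattice up to homothety, so $O_g(\eta')=\eta'(g)$.

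\begin{lemma}\label{type}
Let $\mu$ be an irreducible representation of $GL_\nu(F_\infty)$ with $\mu(\eta')\ne0$. Then $\mu$ is supercuspidal. On inertia, its Langlands parameter is a sum of characters of the form
\[
(\text{a non-trivial tame character})\otimes\LL_\psi(\xi z),\qquad \xi\in k^\times,
\]
and every $\xi$ which occurs does so exactly $h$ times.
\end{lemma}

\begin{proof}
Embed $\kappa\subset\Mat_h(\FF_{q^d})\subset\Mat_\nu(\FF_q)$, and let $J=GL_h(\FF_{q^d})\cdot(1+z^{-1}\Mat_\nu(\OO_\infty))$. Define characters $\vartheta_1,\vartheta_2$ of $J$ by
\[
\vartheta_i(g_0(1+z^{-1}X))=\psi(-\tr(x_i\bar X)).
\]
We claim that $\eta'$ is induced from the class function $\eta\cdot(\vartheta_1-\vartheta_2)$ on $J$. Both functions are supported on the conjugates of the elements $g=t_0(1+yz^{-1}+\cdots)$ of $\kappa[[z^{-1}]]$ with $t_0$ a generator. An element $u\in GL_\nu(\FF_q)$ satisfies $u^{-1}gu\in J$ if and only if $ux_iu^{-1}\in\kappa$. These $u$ form $d$ cosets of $GL_h(\FF_{q^d})$, represented by elements of $\Gal(\kappa/\FF_q)$. So the value at $g$ of the induced function is $\sum_{\gamma\in\Gal(\kappa/\FF_q)}c(t_0^\gamma)\beta(y^\gamma)=\eta'(g)$, as claimed.

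By (\ref{eta}), $\mu^\vee$ therefore contains $R_\chi\otimes\vartheta_i$ for some $i$ and some regular $\chi$. This is the type of the supercuspidal representations attached to the unramified extension $\kappa((z^{-1}))$ and to the characters whose restriction to the units is
\[
t_0(1+yz^{-1}+\cdots)\mapsto\chi(t_0)\,\psi_\nu(-x_iy).
\]
The Langlands parameter of such a representation is induced from an unramified twist of its character, by \cite{BH1}. The lemma follows on restricting to inertia.
\end{proof}

\section{The proof of Theorems \ref{A} and \ref{B}}\label{proof}

\subsection{}
We use the simple trace formula of Deligne and Kazhdan in the following form, comp.~\cite{DKV}. Fix an idele $\alpha$ of $F$ of degree one.

\begin{lemma}\label{simple}
Let $\phi\in C_c^\infty(GL_r(\Ad_F))$ be supported on $\{|\det|=1\}$. Assume:

(i) every $\gamma\in GL_r(F)$ which is conjugate under $GL_r(\Ad_F)$ to an element of the support of $\phi$ has separable irreducible characteristic polynomial;

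(ii) $\phi$ acts by zero on every irreducible subquotient of a representation induced from a cuspidal automorphic representation of a proper Levi subgroup.

\noindent Then
\[
\sum_\Pi\tr\Pi(\phi)=\sum_\gamma\vol\bigl(F(\gamma)^\times\backslash\Ad_{F(\gamma)}^\times/\alpha^{\Z}\bigr)\,O_\gamma(\phi),
\]
where $\Pi$ runs through the cuspidal representations trivial on $\alpha$, and $\gamma$ through the elliptic regular conjugacy classes.
\end{lemma}

\begin{proof}
Consider the action of $\phi$ on $L^2(GL_r(F)\backslash GL_r(\Ad_F)/\alpha^{\Z})$. By (ii) and the spectral decomposition \cite{MW}, it annihilates the orthogonal complement of the cusp forms. The cusp forms of a given level span a finite-dimensional space of compactly supported functions. So the operator has finite rank, and its trace is the integral of $\sum_\gamma\phi(x^{-1}\gamma x)$. By (i), only finitely many conjugacy classes occur, all elliptic regular, and we may unfold the integral.
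\end{proof}

For a cuspidal representation $\Pi$ of $GL_r(\Ad_F)$, let $\V_\Pi$ be the irreducible lisse Weil sheaf attached to it by Lafforgue, \cite{Laf}, VI.9. At every place, its local representation corresponds to $\Pi_v$ after Frobenius semi-simplification, cf.~loc.~cit., VII.5.

\begin{prop}\label{spectral}
There are finite sums over cuspidal representations $\Pi$ of $GL_h(\Ad_F)$, resp.~$\Pi'$ of $GL_{r'}(\Ad_F)$, such that for all sufficiently large $m$ and all generators $\theta$ of $\FF_{q^m}$,
\begin{align*}
H_m(\theta)&=(q^{m/2}-q^{-m/2})\sum_\Pi A(\Pi)\,\tr(\Fr_\pp\,|\,\V_\Pi),\\
H'_m(\theta)&=(q^{m/2}-q^{-m/2})\sum_{\Pi'}A'(\Pi')\,\tr(\Fr_\pp\,|\,\V_{\Pi'}).
\end{align*}
The coefficients do not depend on $m$ or $\theta$, and have the following properties.

a) There is $\Pi$ with $A(\Pi)\ne0$ which is ramified at $\rr_1$ and has $\Pi_\infty\simeq\pi_\sigma$.

b) If $A'(\Pi')\ne0$, the irreducible constituents of $\V_{\Pi'}$ at $o'$ are those of $\sigma^\sharp$, together with unramified characters if $n'<0$, resp.~with one representation of slope $1$ if $n'>0$.

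c) All Weil sheaves which occur with non-zero coefficient are \'etale sheaves.
\end{prop}

\begin{proof}
{\sl Step 1. The test functions.} Let $m>d$ be large. We define functions $\phi_1,\phi_2$ on $GL_h(\Ad_F)$ and $\phi'$ on $GL_{r'}(\Ad_F)$ as products of local factors. At $\pp$ we always take the characteristic function of the integral matrices whose determinant has valuation $1$. The remaining factors are as follows.
\begin{itemize}
\item For $\phi_i$: at $\infty$, the function $f_m$ attached to $\pi_\sigma$; at $\rr_i$, the inflation of $\eta$ to $GL_h(\OO_{\rr_i})$.
\item For $\phi'$, if $n'<0$: at $0$, the function $\tilde f_m$ attached to $\pi_{\sigma^\sharp}$ and $f^\circ=1_{GL_{\nu-h'}(\OO)}$; at $\infty$, the function $\eta'$. Note that $h'\le h<\nu=r'$.
\item For $\phi'$, if $n'>0$: at $\infty$, the function $\tilde f_m$ attached to $\pi_{\sigma^\sharp}$ and $f^\circ=\eta'$.
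\end{itemize}
At all other places we take the unit of the spherical Hecke algebra.

\smallskip
{\sl Step 2. The hypotheses of Lemma \ref{simple}.} In the first two cases, the factor $\eta$, resp.~$\eta'$, is supported on elliptic regular elements. It acts by zero on all irreducible representations which are not supercuspidal, by (\ref{eta}), resp.~Lemma \ref{type}. So (i) and (ii) hold. It remains to consider $\phi'$ when $n'>0$.

For (i), let $\Delta\in\FF_q[z][t]$ be the characteristic polynomial of $\gamma$. Its constant term generates the ideal $(\pp)$. By Lemma \ref{ascent} (a), we have $\Delta=\Delta_1\Delta_2$ over $F_\infty$. Here the roots of $\Delta_1$ have absolute value $>1$. The factor $\Delta_2$ is separable and irreducible, its roots are units, and $\Delta_2\notin\FF_q[t]$.

Suppose that $\Delta$ is reducible over $F$. Then it has a non-trivial monic factor in $\FF_q[z][t]$ with constant term in $\FF_q^\times$. All roots of this factor must be units at $\infty$, so it equals $\Delta_2$. Its coefficients are then polynomials which are bounded at $\infty$, hence constant. This is a contradiction. So $\Delta$ is irreducible, and it is separable because it has a simple root.

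For (ii), suppose that $\phi'$ acts non-trivially on an irreducible subquotient of the representation induced from at least two cuspidal representations $\Pi_1,\Pi_2,\dots$. These are unramified at all finite places. By Lemma \ref{ascent} (d), their cuspidal supports at $\infty$ consist together of one representation $\mu$ as in Lemma \ref{type} and of unramified twists of the members of the cuspidal support of $\pi_{\sigma^\sharp}$. Say that $\mu$ belongs to $\Pi_1$.

Then $\V_{\Pi_1}$ is lisse on $\Af^1_k$, of rank $\nu+h_1$ with $0\le h_1<h'$. At $\infty$ it has the slope $1$ with multiplicity $\nu$, and the slope $s/h'=1+h/h'$ with multiplicity $h_1$. Let $\xi$ be one of the elements which occur in Lemma \ref{type}, and put $\mathcal N=\V_{\Pi_1}\otimes\LL_\psi(-\xi z)$. The formula of Grothendieck, Ogg and Shafarevich gives
\[
\chi_c(\Af^1_k,\mathcal N)=(\nu+h_1)-(\nu-h)-h_1(1+h/h')=h\,(1-h_1/h')>0 .
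\]
But the tame characters in Lemma \ref{type} are non-trivial, so $\mathcal N$ has no inertia coinvariants at $\infty$. Hence $H^0_c=H^2_c=0$ and $\chi_c\le0$, a contradiction.

\smallskip
{\sl Step 3. The geometric sides.} To treat all cases at once, let $(r,l,o)$ stand for $(h,h,\infty)$, resp.~$(r',h',o')$. Suppose that $\gamma$ has a non-zero orbital integral, and put $(E,t)=(F(\gamma),\gamma)$. Then $t$ is a unit away from $\pp$ and $o$. Over $\pp$ it has no pole and exactly one zero, which is simple and of degree $m$. Over $o$ it has no zero and exactly one pole, of local degree $l$. This follows from Lemma \ref{ascent} (a), (b) and the vanishing of the non-elliptic orbital integrals of $f_m$. So $C=(E,t)$ is a spectral curve. It lies in $\mathcal S$, resp., by the definition of $\eta'$, in $\mathcal S'$.

For such a curve, (\ref{lattice}), (\ref{orb}) and Lemma \ref{ascent} (b) give
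\begin{align*}
O_\gamma(\phi_i)&=\deg(\infty_C)\,\Theta_\sigma(t^{-1})\,W_i(C)\prod\nolimits_PI_P,\\
O_\gamma(\phi')&=\deg(\infty_C)\,\Theta_{\sigma^\sharp}(t^{-1})\,W'(C)\prod\nolimits_PI_P .
\end{align*}
As an idele of $E$, the element $\alpha$ has degree $r$. Hence
\[
\deg(\infty_C)\cdot\vol(E^\times\backslash\Ad_E^\times/\alpha^{\Z})=r\vol(C).
\]
So the geometric side for $\phi_1-\phi_2$, resp.~$\phi'$, is $r$ times the sum over $\mathcal S$, resp.~$\mathcal S'$, in Proposition \ref{count}.

\smallskip
{\sl Step 4. The spectral sides.} Let $\phi$ be one of the test functions. For a cuspidal representation $\Pi$ put
\[
A_\phi(\Pi)=e(\Pi_o)\prod_{v\ne o}\tr\Pi_v(\phi_v),
\]
where the factor $\phi_\pp$ is replaced by the unit of the spherical Hecke algebra. This number depends neither on $m$ nor on $\pp$. It vanishes for all but finitely many $\Pi$, since the level is bounded and the factor $e(\Pi_o)$ allows only finitely many unramified twists.

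Twisting $\Pi$ by $\lambda^{\deg\circ\det}$ does not change the factors of $A_\phi(\Pi)$ at $v\neq o$, and it multiplies $\tr(\Fr_\pp|\V_\Pi)$ by $\lambda^m$. Every cuspidal representation arises in exactly $r$ ways as such a twist of one which is trivial on $\alpha$. The trace of $\phi_\pp$ on an unramified $\Pi_\pp$ is $q^{m(r-1)/2}\tr(\Fr_\pp|\V_\Pi)$. By Lemma \ref{ascent} (c), the spectral side is therefore
\[
r\,q^{m(2r-l-1)/2}\sum_\Pi A_\phi(\Pi)\,\tr(\Fr_\pp\,|\,\V_\Pi),
\]
the sum being over all cuspidal $\Pi$. Put $A=A_{\phi_1}-A_{\phi_2}$ and $A'=A_{\phi'}$. Proposition \ref{count} now gives the two formulas, since by (\ref{defr})
\[
-\tfrac h2+\tfrac{h-1}2=-\tfrac12,\qquad -\nu-\tfrac{n'}2+\tfrac{2r'-h'-1}2=-\tfrac12 .
\]

For (a), take $\chi$ with $c_\chi\ne0$, and take $\Pi$ as in (\ref{global}). By (\ref{eta}), $A(\Pi)=(-1)^{h-1}h\,c_\chi\ne0$.

If $e(\Pi'_{o'})\ne0$, the cuspidal support of $\Pi'_{o'}$ is the union of those of $\pi_{\sigma^\sharp}$ and of a representation $\mu_2$ with $\mu_2(f^\circ)\ne0$. This $\mu_2$ is unramified if $n'<0$, and is as in Lemma \ref{type} if $n'>0$. This proves (b).

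Finally, each Weil sheaf which occurs is the twist of an \'etale sheaf by some $\lambda^{\deg}$. It has a local constituent in common with $\sigma$ or $\sigma^\sharp$, and these are integral. So $\lambda$ is an $\ell$-adic unit, which proves (c).
\end{proof}

\subsection{}
We can now show that $\sigma^\sharp=\F\sigma$. The simple perverse sheaves on $\Af^1_{\FF_q}$ form a basis of $\mathsf K$, which is permuted by $\FT$ and by Tate twists. Let $\bar{\mathsf K}$ be the quotient of $\mathsf K$ by the span of the punctual sheaves and of their Fourier transforms. For an irreducible lisse sheaf $\V$ on a dense open subset, let $[\V]$ denote the intermediate extension of $\V[1]$.

By Chebotarev's theorem, two elements of $\mathsf K$ whose traces agree at almost all closed points differ by a combination of punctual sheaves. The operator $x\mapsto x(-\frac12)-x(\frac12)$ is injective on $\bar{\mathsf K}$, because twisting has no finite orbits on the basis. Propositions \ref{pois} and \ref{spectral} therefore give
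\[
\sum_\Pi A(\Pi)\,\FT[\V_\Pi]=\sum_{\Pi'}A'(\Pi')\,[\V_{\Pi'}]\qquad\text{in }\bar{\mathsf K}.
\]
Take $\Pi$ as in Proposition \ref{spectral} (a). The sheaf $\V_\Pi$ is ramified at a finite place, whereas the Fourier transform of a punctual sheaf is lisse on $\Af^1$. So $[\V_\Pi]$ is non-zero in $\bar{\mathsf K}$. It follows that
\[
\FT[\V_\Pi]\simeq[\V_{\Pi'}]\qquad\text{for some }\Pi'\text{ with }A'(\Pi')\ne0 .
\]

The local representation $\V_{\Pi,\infty}$ has the same constituents as $\sigma$. We apply the principle of stationary phase, \cite{La1}, 2.3 and 2.4.

Let $n'>0$. Then the part of $\V_{\Pi',\infty}$ of slopes $>1$ is $\F^{(\infty,\infty)}(\V_{\Pi,\infty})$. By Proposition \ref{spectral} (b), its constituents are those of $\sigma^\sharp$.

Let $n'<0$. Then the quotient of $\V_{\Pi',0}$ by its inertia invariants is $\F^{(\infty,0)}(\V_{\Pi,\infty})$, which has dimension $h'$. The constituents of $\sigma^\sharp$ occur in $\V_{\Pi',0}$, are ramified, and have total dimension $h'$. So they are exactly the constituents of this quotient.

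In both cases the parameters $\F\sigma$ and $\sigma^\sharp$ have the same constituents, and hence they are isomorphic. By Proposition \ref{sharp} and \S\ref{reduction}, this proves Theorems \ref{A} and \ref{B}.\qed

\section{Consequences and an example}\label{conseq}

\subsection{}
We prove Corollary \ref{C}. The substitution $\iota:z\mapsto1/z$ changes the degree $n$ of a parameter to $-n$, and $\F$ changes it to $s-n$. Both preserve $s$. Both are reversible, since $\F^2=[-1]^*(-1)$. If $n>s$, then $\iota\F$ lowers the degree by $s$. Starting from a degree congruent to $\pm1$ modulo $s$, we reach in this way the degree $1$ or $s-1$. In the second case one more application of $\F$ gives the degree $1$.

On characters, $\iota$ acts by $\rho_{\iota\sigma,a}=\rho_{\sigma,a^{-1}}$. By Theorem \ref{A}, $\F$ acts by the finite sum (\ref{finite}). With Remark \ref{determine}, this proves the corollary.\qed

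\smallskip
We write out the first step. Let $\chi$ be a character of $\FF_q((z))^\times$ of Swan conductor $s\ge1$. For $a\in D_m$ of degree $-1$, there is a unique power series $\varphi_a\in\FF_q[[z]]$ with $\varphi_a(a)=\tau^{-m}$. Let $\delta=g^{-1}\tau^{-m}g\in D_{s+1}$, and put $b=g\tau^{s+1}g^{-1}$. Then
\begin{equation}\label{example}
\tr\rho_{\F\chi}(\delta)=(-1)^{s+1}q^{-ms/2}\sum_{a}\chi(\varphi_a)\,\psi_m(\res(ab)),
\end{equation}
where $a=a_1\tau^{-1}+\dots+a_{s+1}\tau^{-s-1}$ with $a_i\in\FF_{q^m}$ and $a_1\ne0$.

\begin{Remark}
As a check on the normalizations, let $s=1$, and let $\chi$ be trivial on $z$ and on $\FF_q^\times$, with $\chi(1+yz)=\psi(y)$. Take $m=2$, $\delta=\tau^{-2}$ and $b=\tau^2$. Write ${\rm N}$ and ${\rm Tr}$ for the norm and trace of $\FF_{q^2}/\FF_q$. The reduced characteristic polynomial of $a$ gives
\[
\varphi_a={\rm N}(a_1)^{-1}z^2\bigl(1-{\rm Tr}(a_2){\rm N}(a_1)^{-1}z+\cdots\bigr).
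\]
So the right side of (\ref{example}) is
\[
q^{-1}\sum_{a_1,a_2}\psi\bigl({\rm Tr}(a_2)(1-{\rm N}(a_1)^{-1})\bigr)=q(q+1).
\]
This is as it should be. The parameter $\F\chi$ is the local monodromy at $\infty$ of a Kloosterman sheaf of rank two, whose determinant is $\Ql(-1)$, and the corresponding representation of the quaternion algebra has dimension $q+1$.
\end{Remark}

\subsection{}
We prove Corollary \ref{D}. For $\Phi\in C_c^\infty(D_m)$ put
\[
Z(\Phi,\sigma_1)=\int_{D_m^\times}\Phi(a)\,q^{m\deg(a)/2}\,\tr\rho_{\sigma_1}(a)\,d^\times a .
\]
This is the zeta integral of Godement and Jacquet at the central point, and $S(\sigma,\sigma_1)=Z(\Phi_{\sigma,m},\sigma_1)$. The character $\psi_m\circ\res$ of $D_m$ is the composite of the reduced trace with the character $\psi\circ\res$ of the center. The self-dual measure is $q^{-m/2}da$. Since $\sigma_1$ is non-unipotent, its $L$-factor is $1$. The functional equation \cite{GJ} therefore reads
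\[
Z(q^{-m/2}\hat\Phi,\sigma_1^\vee)=(-1)^{m-1}\,\varepsilon(\tfrac12,\sigma_1,\psi\circ\res)\,Z(\Phi,\sigma_1).
\]
We take $\Phi=\Phi_{\sigma,m}$ and apply Theorem \ref{A}.\qed

\end{document}
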